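\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Realising finite modules by knotted spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1977 Levine characterised the Alexander modules of $n$-knots, leaving out the case where the first module has $\Z$-torsion. We show that his characterisation does not extend to this case, for any $n\geq2$ and for torsion at any prime. For $2$-knots, we determine exactly which modules killed by $2$ occur as the $2$-primary part of a finite Alexander module.
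\end{abstract}

\maketitle

\section{Introduction}

An \emph{$n$-knot} is a smoothly embedded oriented $n$-sphere in $S^{n+2}$. Its \emph{Alexander modules} are the homology groups $A_q=H_q(\tilde X;\Z)$ of the infinite cyclic cover of its exterior $X$, viewed as modules over $\La=\Z[t^{\pm1}]$. We refer to $A_1$ as \emph{the} Alexander module, and torsion will always mean $\Z$-torsion.

Levine \cite{Lev77} found a list of conditions, recalled in Appendix~\ref{app}, that these modules satisfy. Up to a signature restriction when $n=3$, he proved that every sequence satisfying them comes from a knot, provided that $A_1$ is torsion-free. Torsion in $A_1$ is the one case that his classification leaves open. He returned to it in \cite{Lev78}, but we are not aware of any sequence satisfying his conditions that has been shown not to occur. In this paper we prove that the conditions are not sufficient.

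\begin{theorem}\label{t:main}
For every $n\geq2$ and every prime $p$, there is a sequence of finite modules, killed by $p$, which satisfies Levine's conditions but is not the sequence of Alexander modules of any $n$-knot.
\end{theorem}

When $n=2$, the conditions ask that $A_1$ be finitely generated, that $t-1$ act invertibly on it, and that its torsion submodule carry a non-singular, symmetric, $t$-invariant pairing with values in $\Q/\Z$. This is the \emph{Farber--Levine pairing} \cite{Far77,Lev77}. All the modules
\[
B_k=\La/\big(2,(t^2+t+1)^k\big),\qquad k\geq1,
\]
meet these requirements, and for them we can describe the situation precisely.

\begin{theorem}\label{t:Bk}
Let $k\geq1$.
\begin{enumerate}
\item $B_k$ is the Alexander module of a $2$-knot if and only if $k$ is a power of $2$.
\item If $k$ is not a power of $2$, then no $2$-knot has Alexander module $B_k\oplus A'$ with $A'$ torsion-free.
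\item For every $k$, the module $B_k$ is the torsion submodule of the Alexander module of a $2$-knot.
\end{enumerate}
\end{theorem}

Thus $B_3$, which has $64$ elements, does occur as a torsion submodule, but never as one that splits off.

The source of these restrictions is a constraint on the Jordan blocks of $t$. Given a module $A$ with $A/pA$ finite, let $S\subset\overline{\F}_p$ be the set of eigenvalues of $t$ on $A/pA$. We say that $A$ is \emph{non-resonant at $p$} if $\zeta^j\notin S\cup S^{-1}$ for all $\zeta\in S$ and all $2\leq j\leq p-1$. This is automatic when $p=2$. Below, $f$ always denotes a monic irreducible polynomial over $\F_p$ other than $t$.

\begin{theorem}\label{t:obstruction}
Let $A$ be the Alexander module of a $2$-knot. Suppose that $A$ is non-resonant at $p$, and that its torsion submodule is a direct summand (for instance, that $A$ is finite). If $\La/(p,f^k)$ is a direct summand of $A$, then $k$ is a power of $p$.
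\end{theorem}

Working one prime at a time, the constraint is sharp. Write $\overline T$ for the module $T$ with the action of $t$ inverted.

\begin{theorem}\label{t:classification}
Let $T$ be a finite module which is killed by $p$, is non-resonant at $p$, and on which $t-1$ is invertible. Then $T$ is the $p$-primary part of a finite Alexander module of a $2$-knot if and only if $T\cong\overline T$ and $T$ is a direct sum of modules of the form $\La/(p,f^{p^a})$ with $a\geq0$.
\end{theorem}

Our approach has two points of contact with the work of Golla and Marengon on split links \cite{GM}. They build their examples from twist-spun knots \cite{Zee65} and from open books whose pages are branched covers. They then constrain a hypersurface by lifting it to an infinite cyclic cover, where it becomes a homological section. Twist-spinning also supplies our realisation results. For one step of Theorem~\ref{t:obstruction} we adapt their lifting to a Seifert hypersurface: all its lifts are homologous, so the duality that it defines is compatible with $t$. The new ingredient is to combine this duality with a $p$-fold Massey product.

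The class of a lifted Seifert hypersurface underlies Milnor's duality \cite{Mil68}, and was used by Ruberman to define the Gromov norm of a $2$-knot \cite{Rub90}. The relation between Massey powers and the Bockstein is due to Kraines \cite{Kra66}. The idea of using cohomology operations to show that a module is not realised by a group action goes back to Carlsson's counterexample to Steenrod's problem \cite{Car81}. Restrictions on $2$-knot \emph{groups} beyond duality were already known, see \cite{HW85,Hil02}; ours depend on the module alone.

We do not obtain a complete classification of the modules with torsion. The following two questions are the first that our methods leave unanswered.

\begin{question}
Is non-resonance needed in Theorem~\ref{t:obstruction}? For example, is $\La/(5,(t+1)^3)$ the Alexander module of a $2$-knot?
\end{question}

\begin{question}
If the torsion-free quotient is left unconstrained, is every Farber--Levine pairing realised by a $2$-knot?
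\end{question}

\subsection*{Organisation}
Section~\ref{s:construction} contains the constructions, and Section~\ref{s:obstruction} the Massey product argument. We prove Theorem~\ref{t:main} for $n\geq3$ in Section~\ref{s:high}. In Section~\ref{s:four} we lift Seifert hypersurfaces and prove all the statements about $2$-knots. The appendix collects the facts on knot modules that we use. Unless indicated otherwise, $\Hom$ and $\Ext$ are taken over $\Z$.

\section{The construction}\label{s:construction}

All our examples are obtained from twist-spun knots by satellites and connected sums. Recall that the Alexander module of a connected sum is the direct sum of those of the summands. We call $\Delta\in\La$ \emph{symmetric} if $\Delta(t^{-1})=\Delta(t)$.

\begin{proposition}\label{p:spin}
Let $\Delta\in\La$ be symmetric with $\Delta(1)=1$, and let $m\geq1$. Then there is a $2$-knot with Alexander module $\La/(\Delta,t^m-1)$.
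\end{proposition}

\begin{proof}
There is a knot $J\subset S^3$ with Alexander module $\La/(\Delta)$, by \cite{Lev65}; see also \cite[Section~7.C]{Rol76}. By \cite{Zee65}, the $m$-twist spin of $J$ is the binding of an open book on $S^4$. The page is the punctured $m$-fold branched cover $\Sigma_m(J)$, and the monodromy is the canonical deck transformation. The Alexander module of the binding is therefore $H_1(\Sigma_m(J))\cong\La/(\Delta,t^m-1)$.
\end{proof}

The next operation is a special case of the satellite construction, for which see \cite{Kan83}.

\begin{lemma}\label{l:satellite}
If $A$ is the Alexander module of a $2$-knot $K$ and $r\geq1$, then so is the module $A^{(r)}$ obtained by substituting $t^r$ for $t$ in a presentation of $A$.
\end{lemma}

\begin{proof}
Let $O\subset S^4$ be the unknot, and let $\gamma\subset S^4\setminus O$ be an embedded loop representing $r$ times the meridian. The exterior of $\gamma$ in $S^4$ is $S^2\times D^2$. Identify it with a tubular neighbourhood of $K$, and let $K'$ be the image of $O$.

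The exterior of $K'$ is the union of the exterior $X$ of $K$ and the exterior of $O\cup\gamma$. The latter has fundamental group $\Z$, and the meridian of $K$ is identified with $\gamma$. So the infinite cyclic cover consists of a simply connected piece together with $r$ copies of $\tilde X$, each attached along $\R\times S^2$. The generator $t$ permutes these copies cyclically, and $t^r$ acts on each as its deck transformation. Hence the first homology is $A^{(r)}$.
\end{proof}

Note that $g(t^{p^a})=g(t)^{p^a}$ for $g\in\F_p[t]$. This is how Jordan blocks of size $p^a$ arise.

\begin{proposition}\label{p:realise}
Let $g\in\F_p[t]$ be square-free, and suppose that its set of roots avoids $0$ and $1$ and is closed under inversion. For each $a\geq0$ there is a $2$-knot whose Alexander module is finite, with $p$-primary part $\La/(p,g^{p^a})$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:satellite}, we may assume that $a=0$. Choose $m$ prime to $p$ such that $g$ divides $t^m-1$, and let $\Z_p$ denote the $p$-adic integers. The ring $R=\Z_p[t]/(t^m-1)$ is a product of discrete valuation rings with uniformiser $p$, one for each irreducible factor of $t^m-1$ modulo $p$. Let $e\in R$ be the idempotent corresponding to the factors of $g$, and put
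\[
\delta=pe+(1-e).
\]
Then $\delta$ is invariant under $t\mapsto t^{-1}$, and $\delta(1)=1$.

Every invariant element of $R/p^2R$ is the image of a symmetric Laurent polynomial. (If $m$ is even then $p$ is odd, and $t^{m/2}=\frac12(t^{m/2}+t^{-m/2})$.) Pick a symmetric $\Delta$ congruent to $\delta$ modulo $p^2R$. After adding an integer multiple of $p^2$, we have $\Delta(1)=1$.

The module $A=\La/(\Delta,t^m-1)$ is a finitely generated abelian group, and
\[
A\otimes\Z_p=R/\Delta R=eR/peR\cong\La/(p,g).
\]
In particular $A$ is finite, and Proposition~\ref{p:spin} realises it.
\end{proof}

If we allow a torsion-free quotient, Jordan blocks of every size appear. We write $\Phi_d$ for the $d$-th cyclotomic polynomial, so that $B_k=\La/(2,\Phi_3^k)$.

\begin{proposition}\label{p:nonsplit}
For each $k\geq1$, there is a twist-spun knot whose Alexander module has torsion submodule $B_k$.
\end{proposition}

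\begin{proof}
Choose $a$ with $k\leq2^a$, and put $s=t^{2^a}$. Write $k-1=\sum_{i\in I}2^{i-1}$ with $I\subset\{1,\dots,a\}$, and let $I'$ be the complement of $I$. Set
\[
g=\Phi_3\prod_{i\in I}\Phi_{3\cdot2^i},\qquad \Psi=\prod_{i\in I'}\Phi_{3\cdot2^i}.
\]
Then $g\Psi=\Phi_3(s)$ and $\Psi(1)=1$. Since $\Phi_{3\cdot2^i}\equiv\Phi_3^{2^{i-1}}\pmod2$ for $i\geq1$, we also have $g\equiv\Phi_3^k\pmod2$.

Up to a power of $t$, the polynomial $\Psi\cdot\Phi_6(s)$ is symmetric, and its value at $1$ is $1$. Proposition~\ref{p:spin}, with $m=3\cdot2^a$, gives a knot with Alexander module
\[
A=\La/\big(\Psi\,\Phi_6(s),\ \Psi\,(s-1)g\big).
\]
Multiplication by $\Psi$ yields an exact sequence
\[
0\to\La/\big(\Phi_6(s),(s-1)g\big)\to A\to\La/(\Psi)\to0,
\]
whose last term is torsion-free. Now $s-1$ is a unit modulo $\Phi_6(s)$, and $\Phi_6(s)=\Phi_3(s)-2s$ is congruent to $-2s$ modulo $g$. The first term is therefore $\La/(2,g)=B_k$.
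\end{proof}

\section{The obstruction}\label{s:obstruction}

Fix a prime $p$, an irreducible polynomial $f$, a root $\zeta$ of $f$, and let $F=\F_p(\zeta)$. In this section $Z$ is a connected infinite cyclic cover of a compact manifold, with finite-dimensional homology over $\F_p$. The deck transformation $t$ acts on cohomology by pull-back. If $B$ is a direct summand of the module $H_1(Z)$, the universal coefficient theorem gives $t$-equivariant inclusions
\[
\Ext(B,F)\subset\Ext(H_1(Z),F)\subset H^2(Z;F).
\]

\begin{proposition}\label{p:key}
Let $B=\La/(p,f^k)$ be a direct summand of $H_1(Z)$. Suppose that:
\begin{enumerate}
\item[(a)] for $2\leq j\leq p-1$, the element $\zeta^j$ is not an eigenvalue of $t$ on $H^1(Z;F)$ or on $H^2(Z;F)$;
\item[(b)] $\Ext(B,F)$ has a $t$-invariant complement in $H^2(Z;F)$.
\end{enumerate}
Then $k$ is a power of $p$.
\end{proposition}

Let $G=\pi_1(Z)$. After choosing a path from the base point to its translate, $t$ acts on $G$ by an automorphism. The natural map $H^i(G;F)\to H^i(Z;F)$ is $t$-equivariant, bijective for $i=1$, and injective for $i=2$. We can therefore work with the inhomogeneous cochains $C^i$ of $G$, with trivial coefficients in $F$. On $1$-cochains,
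\[
dc(g,h)=c(g)+c(h)-c(gh),\qquad (c\cup c')(g,h)=c(g)c'(h).
\]
For $\xi\in F$, let $C^i_\xi$ be the space of cochains killed by some power of $t-\xi$. Cup products and pointwise products are $t$-equivariant, so both send $C_\xi\times C_{\xi'}$ to $C_{\xi\xi'}$.

Consider the integral polynomial
\[
w(\alpha,\beta)=\frac{(\alpha+\beta)^p-\alpha^p-\beta^p}{p}.
\]
A homomorphism $x\colon G\to F$ determines a $2$-cocycle $w_x(g,h)=w(x(g),x(h))$. The first lemma is an equivariant form of Kraines's formula \cite{Kra66}. Let $V=\Hom(G,F)\cap C^1_\zeta$, and let $t$ act diagonally on tensor powers of $V$.

\begin{lemma}\label{l:massey}
Under assumption \textup{(a)}, there is a $t$-equivariant linear map $\mu\colon V^{\otimes p}\to H^2(G;F)$ such that $\mu(x^{\otimes p})=-[w_x]$ for all $x\in V$.
\end{lemma}

\begin{proof}
Let $\xi=\zeta^j$ with $2\leq j\leq p-1$. We first claim that $d$ maps $C^1_\xi$ bijectively onto the space of cocycles in $C^2_\xi$. By (a), the operator $t-\xi$ is invertible on $\Hom(G,F)=H^1(G;F)$, which gives injectivity. Suppose that $z$ is a $2$-cocycle with $(t-\xi)^Nz=0$. By (a) its class vanishes, so $z=dc$ for some $c\in C^1$. Then $(t-\xi)^Nc$ is a cocycle, so it equals $(t-\xi)^Ny$ for some $y\in\Hom(G,F)$. The cochain $c-y$ lies in $C^1_\xi$ and has coboundary $z$, proving the claim.

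For $x_1,\dots,x_j\in V$ we now define cochains by induction on $j$. Put $c(x_1)=x_1$, and for $2\leq j\leq p$ put
\[
z(x_1,\dots,x_j)=\sum_{i=1}^{j-1}c(x_1,\dots,x_i)\cup c(x_{i+1},\dots,x_j)\in C^2_{\zeta^j}.
\]
For $j\leq p-1$, let $c(x_1,\dots,x_j)$ be the unique element of $C^1_{\zeta^j}$ with coboundary $-z(x_1,\dots,x_j)$. This makes sense because $z(x_1,\dots,x_j)$ is a cocycle: by the Leibniz rule, each triple product occurs in its coboundary twice, with opposite signs. By uniqueness, $c$ and $z$ are multilinear and $t$-equivariant. We set
\[
\mu(x_1\otimes\dots\otimes x_p)=[z(x_1,\dots,x_p)].
\]

Suppose that all the $x_i$ are equal to $x$. For $j\leq p-1$, the pointwise power $x^j/j!$ lies in $C^1_{\zeta^j}$, and by the binomial theorem it satisfies the equation defining $c(x,\dots,x)$. So it is equal to that cochain. For $j=p$ we obtain
\[
z(x,\dots,x)(g,h)=\sum_{i=1}^{p-1}\frac{x(g)^i\,x(h)^{p-i}}{i!\,(p-i)!}=\frac{w_x(g,h)}{(p-1)!}=-w_x(g,h).\qedhere
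\]
\end{proof}

The second lemma singles out the powers of $p$.

\begin{lemma}\label{l:jordan}
Let $U$ be a single Jordan block of size $k$ and eigenvalue $\zeta$, and let $x\in U$ be an eigenvector. If $k$ is not a power of $p$, then $x^{\otimes p}\in(t-\zeta^p)^k\,U^{\otimes p}$.
\end{lemma}

\begin{proof}
Identify $U$ with $F[\alpha]/(\alpha^k)$ so that $t=\zeta(1+\alpha)$ and $x=\alpha^{k-1}$. Then $U\otimes U=F[\alpha,\beta]/(\alpha^k,\beta^k)$, and $t-\zeta^2$ acts as multiplication by $\zeta^2(\alpha+\beta+\alpha\beta)$.

As $k$ is not a power of $p$, there is some $0<i<k$ with $\binom ki\not\equiv0\pmod p$. The only non-zero monomial of degree at least $2k-2$ is $\alpha^{k-1}\beta^{k-1}=x\otimes x$, so
\[
(\alpha+\beta+\alpha\beta)^k\,\alpha^{k-1-i}\beta^{i-1}=\binom ki\,x\otimes x.
\]
Hence $x\otimes x=(t-\zeta^2)^ku$ for some $u\in U\otimes U$. Since $tx=\zeta x$, it follows that
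\[
(t-\zeta^p)^k\big(u\otimes x^{\otimes(p-2)}\big)=\zeta^{k(p-2)}\,x^{\otimes p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Suppose that $k$ is not a power of $p$. The projection $G\to H_1(Z)\to B$ embeds $\Hom(B,F)$ in $\Hom(G,F)$. Since $f$ has simple roots, the generalised $\zeta$-eigenspace $U\subset V$ of $\Hom(B,F)$ is a single Jordan block of size $k$. Let $x\in U$ be an eigenvector.

The cocycle $w_x$ is pulled back from a symmetric cocycle on $B$, so its class lies in $\Ext(B,F)$. We claim that this class is non-zero. If $\omega$ is a coboundary on $B$, then $\sum_{i=0}^{p-1}\omega(ib,b)=0$ for every $b\in B$. On the other hand,
\[
\sum_{i=0}^{p-1}w\big(i\,x(b),x(b)\big)=(p^{p-1}-1)\,x(b)^p=-x(b)^p,
\]
which does not vanish for all $b$. This proves the claim.

By (b), there is a $t$-equivariant projection $\rho\colon H^2(Z;F)\to\Ext(B,F)$. The image of $U^{\otimes p}$ under $\rho\circ\mu$ lies in the generalised $\zeta^p$-eigenspace of $\Ext(B,F)$. This eigenspace is killed by $(t-\zeta^p)^k$, because $f(t)^k$ kills $B$ and $\zeta^p$ is a simple root of $f$. Lemmas~\ref{l:massey} and~\ref{l:jordan} now give
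\[
[w_x]=\rho[w_x]=-\rho\mu(x^{\otimes p})\in(t-\zeta^p)^k\,\rho\mu(U^{\otimes p})=0,
\]
a contradiction.
\end{proof}

\section{Higher-dimensional knots}\label{s:high}

\begin{proof}[Proof of Theorem~\ref{t:main} for $n\geq3$]
Let $\zeta$ generate the multiplicative group of $\F_{p^3}$, let $f$ be its minimal polynomial, and let $B=\La/(p,f^{p+1})$. Consider the sequence
\[
A_1=B,\qquad A_{n-1}=\overline{\Hom(B,\Q/\Z)},\qquad A_q=0\ \text{ for all other }q\geq1.
\]
It satisfies Levine's conditions: $t-1$ is invertible because $\zeta\neq1$, duality holds by construction, and there is no middle-dimensional pairing to specify.

The eigenvalues of $t$ on $A_1$ form the set $S=\{\zeta,\zeta^p,\zeta^{p^2}\}$, and those on $A_{n-1}$ form $S^{-1}$. The six exponents $\pm1,\pm p,\pm p^2$ are distinct modulo $p^3-1$, and none is congruent to an integer between $2$ and $p-1$. So $S\cap S^{-1}=\varnothing$, and $\zeta^j\notin S\cup S^{-1}$ for $2\leq j\leq p-1$.

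Suppose that an $n$-knot realises the sequence, and let $Z=\tilde X$. Then $H^1(Z;F)=\Hom(B,F)$, and there is an equivariant exact sequence
\[
0\to\Ext(B,F)\to H^2(Z;F)\to\Hom(A_2,F)\to0.
\]
The eigenvalues on the left-hand term lie in $S$. The right-hand term vanishes if $n\geq4$, and has eigenvalues in $S^{-1}$ if $n=3$. Thus condition (a) of Proposition~\ref{p:key} holds. So does (b), since the two outer terms have no eigenvalue in common. The proposition then says that $p+1$ is a power of $p$, which is absurd.
\end{proof}

\section{Knots in dimension $4$}\label{s:four}

Let $K$ be a $2$-knot with exterior $X$ and Alexander module $A$, and let $T\subset A$ be the torsion submodule. When $A$ is infinite, the outer terms of the universal coefficient sequence may share eigenvalues. We verify condition (b) by lifting a Seifert hypersurface instead.

Let $M=X\cup(S^1\times D^3)$ be the closed $4$-manifold obtained by surgery on $K$. Its infinite cyclic cover is $\tilde M=\tilde X\cup(\R\times D^3)$. So $H_1(\tilde M)=A$, and $H_*(\tilde M;\F_p)$ is finite-dimensional.

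\begin{lemma}\label{l:lift}
There is an isomorphism $D\colon H^2(\tilde M;\F_p)\to A/pA$ which satisfies $D\circ t=t^{-1}\circ D$ and carries $\Ext(A,\F_p)$ onto $T/pT$.
\end{lemma}

\begin{proof}
Cap off a connected Seifert hypersurface for $K$ with a $3$-ball, to obtain a closed oriented $3$-manifold $Y\subset M$. The cover $\tilde M$ is a chain of copies of $M$ cut open along $Y$. Hence $Y$ lifts, and any two consecutive lifts cobound a compact $4$-manifold. All the lifts therefore represent the same class $y\in H_3(\tilde M;\Z)$, and $t_*y=y$. The preimage of a meridian is a properly embedded line that meets each lift once, so $y$ is non-zero modulo $p$.

By Milnor's duality theorem (Theorem~\ref{t:milnor}), the map $D(u)=u\cap y$ is an isomorphism from $H^2(\tilde M;\F_p)$ to $H_1(\tilde M;\F_p)=A/pA$. It has the required equivariance, since $t_*(t^*u\cap y)=u\cap t_*y=u\cap y$.

Because $T$ is finite and $A/T$ is torsion-free, $T$ is a direct summand of $A$ as an abelian group, and $\Ext(A/T,\F_p)=0$. Consequently $\Ext(A,\F_p)=\Ext(T,\F_p)$. This space has the same dimension as $T/pT\subset A/pA$. Each of its elements is the reduction of a class in the finite subgroup $\Ext(T,\Z)\subset H^2(\tilde M;\Z)$, and the cap product of such a class with $y$ is a torsion element of $A$. So $D$ maps $\Ext(A,\F_p)$ into $T/pT$, and hence onto it.
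\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:obstruction}]
We apply Proposition~\ref{p:key} to $Z=\tilde M$ and to the summand $B=\La/(p,f^k)$ of $A$. Let $S$ be the set of eigenvalues of $t$ on $A/pA$; it contains the root $\zeta$ of $f$. The eigenvalues on $H^1(\tilde M;F)$ lie in $S$, and by Lemma~\ref{l:lift} those on $H^2(\tilde M;F)$ lie in $S^{-1}$. Condition (a) thus follows from non-resonance.

By hypothesis $T$ is a direct summand of the module $A$, so $T/pT$ has a $t$-invariant complement in $A/pA$. By Lemma~\ref{l:lift} and extension of scalars, $\Ext(A,F)$ has a $t$-invariant complement in $H^2(\tilde M;F)$. Since $\Ext(B,F)$ is an invariant summand of $\Ext(A,F)$, condition (b) holds too.
\end{proof}

\begin{remark}
For $p=2$ the map $\mu$ is the cup product. In this case the argument says that the triple cup product of $Y$, restricted to $H^1(\tilde M;\F_2)$, is invariant under $t$. By Postnikov's relation (see \cite{Tur84}), the values $\langle x\cup x\cup x',[Y]\rangle$ are determined by the linking form. So the pairing on $T$ must lift to an invariant trilinear form, and Lemma~\ref{l:jordan} shows that this is not always possible.
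\end{remark}

We can now prove the remaining statements from the introduction.

\begin{proof}[Proof of Theorem~\ref{t:main} for $n=2$]
Let $\zeta\in\F_{p^2}$ have multiplicative order $p+1$. Its conjugate is $\zeta^p=\zeta^{-1}$, so its minimal polynomial has the form $f=t^2-ct+1$. Put $A_1=\La/(p,f^{p+1})$ and $A_2=0$. By Lemma~\ref{l:pairing}, this sequence satisfies Levine's conditions. No integer between $2$ and $p-1$ is congruent to $\pm1$ modulo $p+1$, so $A_1$ is non-resonant at $p$. Since $p+1$ is not a power of $p$, Theorem~\ref{t:obstruction} shows that $A_1$ is not realised.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Bk}]
Part (2), and with it the `only if' direction of (1), is the case $p=2$ of Theorem~\ref{t:obstruction}. For the converse, the $3$-twist-spun trefoil has Alexander module
\[
\La/(t^2-t+1,\ t^3-1)=\La/(2,\ t^2+t+1)=B_1.
\]
Lemma~\ref{l:satellite} with $r=2^a$ then realises $B_{2^a}$. Part (3) is Proposition~\ref{p:nonsplit}.
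\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classification}]
As $T$ is a finite module over the principal ideal domain $\F_p[t^{\pm1}]$, it is a direct sum of modules $\La/(p,f^k)$. In particular, $\Hom(T,\Q/\Z)\cong T$.

Suppose that $T$ is the $p$-primary part of a finite Alexander module $A$. Condition (L2) gives $T\cong\overline T$. Moreover $T$ is a direct summand of $A$ and $A/pA\cong T$, so Theorem~\ref{t:obstruction} shows that each exponent $k$ is a power of $p$.

Conversely, suppose that $T\cong\overline T$ and that all the exponents are powers of $p$. If the reciprocal $f^*$ of $f$ is different from $f$, then $\La/(p,f^k)$ and $\La/(p,(f^*)^k)$ occur in $T$ equally often, and we pair them up. This expresses $T$ as a direct sum of modules $\La/(p,g^{p^a})$, where $g=f=f^*$ or $g=ff^*$. No such $g$ vanishes at $1$, because $t-1$ is invertible on $T$. Proposition~\ref{p:realise} provides a knot for each summand, and we take their connected sum.
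\end{proof}

\begin{remark}
The $2$-twist-spun trefoil has Alexander module $\La/(3,t+1)$, and the modules $\La/(3,(t+1)^k)$ are non-resonant at $3$. Arguing as for Theorem~\ref{t:Bk}, we find that $\La/(3,(t+1)^k)$ is the Alexander module of a $2$-knot if and only if $k$ is a power of $3$.
\end{remark}

\appendix
\section{Knot modules}\label{app}

Let $A_q$ be the Alexander modules of an $n$-knot, let $T_q$ be the torsion submodule of $A_q$, and put $F_q=A_q/T_q$. We let $t$ act on $\Hom(T_q,\Q/\Z)$ by precomposition. \emph{Levine's conditions} \cite{Lev77} are the following.
\begin{enumerate}
\item[(L1)] For $q\geq1$, the module $A_q$ is finitely generated and $t-1$ acts invertibly on it. Moreover $T_n=0$, and $A_q=0$ for $q>n$.
\item[(L2)] There are isomorphisms $\overline{F_q}\cong\Ext^1_\La(F_{n+1-q},\La)$ for $1\leq q\leq n$, and $\overline{T_q}\cong\Hom(T_{n-q},\Q/\Z)$ for $1\leq q\leq n-1$.
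\item[(L3)] If $n=2q-1$, the isomorphism for $F_q$ is adjoint to a $(-1)^{q+1}$-Hermitian pairing. If $n=2q$, the isomorphism for $T_q$ is adjoint to a $(-1)^{q+1}$-symmetric pairing.
\end{enumerate}
When $n=3$ there is also a condition on the signature of the pairing on $F_2$. It is vacuous for our examples, in which every $F_q$ vanishes. Condition (L1) implies that $T_q$ and $A_q/pA_q$ are finite, and hence that $H_*(\tilde X;\F_p)$ is finite-dimensional.

We use Milnor's duality theorem in the following form.

\begin{theorem}[{\cite[Section~4]{Mil68}}]\label{t:milnor}
Let $\tilde M$ be a connected infinite cyclic cover of a closed, oriented, smooth $4$-manifold, and suppose that $H_*(\tilde M;\F_p)$ is finite-dimensional. Then $H^3(\tilde M;\F_p)\cong\F_p$, and the cup product
\[
H^2(\tilde M;\F_p)\times H^1(\tilde M;\F_p)\to H^3(\tilde M;\F_p)
\]
is a non-singular pairing.
\end{theorem}

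Finally, we check that our examples in dimension $4$, including the modules $B_k$, carry the pairing required by (L3).

\begin{lemma}\label{l:pairing}
Let $f=t^2-ct+1$ be irreducible over $\F_p$, and let $k\geq1$. Then $B=\La/(p,f^k)$ has a non-singular, symmetric, $t$-invariant pairing with values in $\F_p\subset\Q/\Z$.
\end{lemma}

\begin{proof}
Put $z=t+t^{-1}$, so that $f=t(z-c)$. The ring $B$ is free over $R_0=\F_p[z]/((z-c)^k)$ with basis $1,t$. Let $b\mapsto\bar b$ be the involution that inverts $t$. The $R_0$-valued form $(b,b')\mapsto b\,\overline{b'}+\bar b\,b'$ is symmetric and $t$-invariant, and its matrix in this basis is
\[
\begin{pmatrix}2&z\\z&2\end{pmatrix}.
\]
The determinant $4-z^2$ is a unit, because $f$ is irreducible and so $c\neq\pm2$. Composing the form with the functional $R_0\to\F_p$ that extracts the coefficient of $(z-c)^{k-1}$ gives the required pairing.
\end{proof}

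\end{document}
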